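\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{MThm}{Main Theorem}
\newtheorem{Coro}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Local detection of stabilized and weakly reducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of times a Heegaard splitting can be destabilized is exactly the largest genus of its intersection with a ball. More generally, a Heegaard surface can be made a connected sum along any separating sphere without losing genus on either side. The argument is elementary, and it also yields Waldhausen's theorem, the strong Haken theorem and the Gordon conjecture. We then show that a splitting of genus at least two is strongly irreducible if and only if all its spines are locally unknotted, which is the converse of a theorem of Johnson.
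\end{abstract}

\maketitle

\section{Introduction}

In this paper we ask what can be learned about an arbitrary Heegaard splitting by looking at it inside a ball. A stabilization is visible in a ball, as an unknotted handle. One hopes that, however the ball is placed, nothing else can put genus inside it.

Earlier work on this question concerns mostly strongly irreducible splittings. Scharlemann~\cite{local} showed that such a surface meets a ball in an unknotted planar surface, provided the boundary of the ball meets both handlebodies incompressibly. There are versions for handlebodies~\cite{js} and for knot exteriors~\cite{kr}. Johnson~\cite{johnson} showed that the spines of such a splitting are locally unknotted. For general splittings, Frohman~\cite{frohman} showed that a splitting is reducible if a cycle of its spine lies in a ball.

We will make no assumption on the splitting or on the position of the ball. We will show that balls detect stabilization and weak reducibility exactly.

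Throughout, $M$ is a closed, connected, oriented 3-manifold. A \textit{Heegaard splitting} $(\Sigma,H_1,H_2)$ is a decomposition of $M$ into an ordered pair of handlebodies with common boundary $\Sigma$. We usually denote it by $\Sigma$. A \textit{$k$-fold stabilization} of a splitting is the result of adding $k$ unknotted handles to it. It is unique up to isotopy. A splitting is \textit{weakly reducible} if $H_1$ and $H_2$ contain essential disks with disjoint boundaries, and \textit{strongly irreducible} otherwise. For a compact orientable surface $F$, let $g(F)$ be the sum of the genera of its components.

\begin{Def}
Let $S$ be a sphere which separates $M$ into $W_1$ and $W_2$, and let $M_i$ be $W_i$ capped off with a ball. If $\Sigma$ meets $S$ transversely in one circle, then $\Sigma\cap W_i$, capped off with a disk, is a Heegaard surface $\Sigma_i$ for $M_i$. We call $\Sigma$ the \textit{connected sum of $\Sigma_1$ and $\Sigma_2$ along $S$}. Its isotopy class depends only on those of $\Sigma_1$ and $\Sigma_2$.
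\end{Def}

Our main result is this:

\begin{MThm}
Let $\Sigma$ be a Heegaard splitting of $M$.
\begin{enumerate}
\item $\Sigma$ is a $k$-fold stabilization if and only if there is a ball $B\subset M$, with boundary transverse to $\Sigma$, such that $g(\Sigma\cap B)\geq k$.
\item Let $S$ be any sphere transverse to $\Sigma$ which separates $M$ into $W_1$ and $W_2$. Then $\Sigma$ is isotopic to the connected sum along $S$ of splittings $\Sigma_1$, $\Sigma_2$ with $g(\Sigma_i)\geq g(\Sigma\cap W_i)$ for $i=1,2$.
\end{enumerate}
\end{MThm}

In particular, a Heegaard surface is unstabilized if and only if it meets every ball in a planar surface.

To state the second result we recall some terms from~\cite{johnson}. A \textit{spine} of $\Sigma$ is a graph $K=K_1\cup K_2$ such that $H_i$ is a regular neighborhood of $K_i$. Let $B$ be a ball with boundary transverse to $K$. The graph $K\cap B$ is \textit{unknotted} if it is parallel in $B$ to a graph in $\partial B$.

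\begin{Def}
Disconnect $K$ by cutting it at finitely many points other than vertices. Let $G$ be one of the pieces and $\partial G$ its set of ends. A \textit{trivial cone} is an embedding of $G\times I$ with $G\times\{0\}=G$ and with interior disjoint from $K$, such that $(G\times\{1\})\cup(\partial G\times I)$ lies in $\partial B$ and $G\times I$ approaches this set from outside $B$. The spine $K$ is \textit{locally unknotted} if $K\cap B$ is unknotted for every ball $B$ which has no trivial cones.
\end{Def}

\begin{Def}
A \textit{core} of $\Sigma$ is a simple closed curve contained in some spine. A core has a knot $J\subset S^3$ as a \textit{local knot} if some ball meets the core in a single arc, of knot type $J$.
\end{Def}

\begin{Thm}\label{spinethm}
For a Heegaard splitting $\Sigma$ of genus at least two, the following are equivalent:
\begin{enumerate}
\item[(a)] $\Sigma$ is strongly irreducible.
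\item[(b)] Every spine of $\Sigma$ is locally unknotted.
\item[(c)] No core of $\Sigma$ has a non-trivial local knot.
\end{enumerate}
Moreover, if $\Sigma$ is weakly reducible then every two-bridge knot is a local knot of some core.
\end{Thm}

The implication from (a) to (b) is the main theorem of~\cite{johnson}. The only locally knotted spines given there belong to stabilized splittings. A related connection between composite knots and weak reducibility, for knot exteriors, was studied by Moriah~\cite{moriah}.

In Section~\ref{cutsect} we cut a Morse function along a sphere and cap its level curves with disks. This gives a Heegaard splitting of each side. Every tangency between the sphere and the level surfaces gives a handle to exactly one side, so the two genera add up to the original genus. In Section~\ref{movesect} we move the sphere, and show that this only passes stabilizations from one side to the other. The Main Theorem is proved in Section~\ref{mainsect} and Theorem~\ref{spinethm} in Section~\ref{spinesect}. Capping the level curves of a sphere is an idea of Alexander~\cite{alexander}. Following a moving sphere through a sweep-out by Cerf theory is the method of~\cite{rs}, \cite{johnson} and~\cite{fs}.

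As a measure of its strength, the method gives short proofs of three known theorems: Waldhausen's theorem~\cite{wald}; the strong form of Haken's theorem~\cite{haken}, due to Scharlemann~\cite{strong} and reproved by Hensel and Schultens~\cite{hs}; and the Gordon conjecture, proved by Bachman~\cite{bachman} and by Qiu and Scharlemann~\cite{qs}. None of these is assumed. The method does not settle how many stabilizations are needed to relate two given splittings; for that problem see~\cite{upper}.

\section{Cutting a Morse function along a sphere}\label{cutsect}

\begin{Def}
A \textit{filtration} of $M$ is a sequence of compact 3-dimensional submanifolds $\emptyset=A_0\subset A_1\subset\dots\subset A_n=M$ in which each $A_j$ is a regular neighborhood either of $A_{j-1}$ (a \textit{trivial step}) or of $A_{j-1}$ with one handle attached.
\end{Def}

The sublevel sets of a Morse function with distinct critical values form a filtration, and every filtration arises in this way. A filtration determines a Heegaard splitting by \textit{amalgamation}~\cite{schultens}: slide the feet of each 1-handle off the earlier 2-handles, and let $H_1$ be the union of the 0-handles and 1-handles. If there are $n_k$ handles of index $k$, the genus is $1+n_1-n_0$. We will use three standard facts.

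\begin{enumerate}
\item[(F1)] Up to isotopy, the splitting depends only on the submanifolds $A_j$, and not on the choice of handles or on trivial steps \cite[Proposition 3.1]{lackenby}.
\item[(F2)] The splitting does not change if two consecutive, disjoint handles are attached in the opposite order.
\item[(F3)] Suppose consecutive handles of indices $k$ and $k+1$ \textit{cancel}, meaning that the attaching sphere of the second meets the belt sphere of the first transversely in one point. Deleting them destabilizes the splitting if $k=1$, and does not change it if $k=0$ or $2$.
\end{enumerate}

For (F2), the two orders have the same amalgamation. For (F3), the two handles form a ball attached along a disk, and the other handles can be kept away from this ball. See~\cite{laudenbach} for a treatment in terms of Morse functions.

\begin{Lem}\label{levellem}
If a filtration has splitting $\Sigma$, then $g(\partial A_j)\leq g(\Sigma)$ for all $j$.
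\end{Lem}

\begin{proof}
Suppose $A_j$ has $c$ components and contains $m_k$ handles of index $k$. By duality, $g(\partial A_j)\leq b_1(A_j)\leq m_1-m_0+c$. The remaining 1-handles connect these $c$ components and the remaining 0-handles, so $n_1-m_1\geq c+(n_0-m_0)-1$. Together these give $g(\partial A_j)\leq 1+n_1-n_0$.
\end{proof}

Now let $f$ be a Morse function on $M$ with distinct critical values, and let $\Sigma$ be its splitting. Let $S$ be a sphere separating $M$ into $W_1$ and $W_2$.

\begin{Def}
The sphere $S$ is in \textit{general position} if it misses the critical points of $f$, the restriction $f|_S$ is Morse, and all critical points of $f$ and $f|_S$ have different values. A critical point of $f|_S$ is a \textit{tangency}. At a tangency, $f$ increases towards exactly one side of $S$. We say that the tangency \textit{enters} that side and \textit{leaves} the other.
\end{Def}

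Let $R_t=S\cap\{f\leq t\}$. When $t$ passes a tangency of index $k$, the surface $R_t$ grows by a neighborhood of a $k$-cell $e\subset S$. The tangency is a \textit{minimum} if $k=0$ and a \textit{maximum} if $k=2$. For $k=1$, it is a \textit{merge} if the ends of $e$ lie on different circles of $\partial R_t$, and a \textit{split} if they lie on the same circle.

There are two ways to extend this change to one side of $S$. Let $Y$ be a 3-manifold with boundary $S$, and let $Z\subset Y$ be a compact 3-dimensional submanifold with $Z\cap S=R_t$.

\begin{Def}
To add a \textit{slab} to $Z$ is to replace it by a regular neighborhood in $Y$ of $Z\cup e$. To add a \textit{fin} is to replace it by a regular neighborhood of $Z\cup E$. Here $E\subset Y$ is a $(k+1)$-cell with interior disjoint from $Z\cup S$, whose boundary consists of $e$ and a $k$-cell $e'$ in the frontier of $Z$.
\end{Def}

Near a tangency there are coordinates in which $S=\{z=0\}$ and $f=z+Q(x,y)$ up to a constant, with $Q$ a non-degenerate quadratic form. From this model, $W_i\cap\{f\leq t\}$ gains a slab if the tangency enters $W_i$, and a fin if it leaves $W_i$. In both cases the change takes place near the tangency.

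Let $C$ be a ball with $\partial C=S$. We will build increasing submanifolds $C_t\subset C$ such that $C_t\cap S=R_t$ and the frontier of $C_t$ consists of disks. The pieces into which these disks cut $C$ are then balls. Start with the empty set and treat each tangency as follows.

\begin{itemize}
\item At a minimum, add a slab. This creates a new frontier disk.
\item At a merge, add a slab. This joins two frontier disks by a band.
\item At a split, join the ends of $e$ by an arc $e'$ in the frontier disk which contains them. The curve $e\cup e'$ lies in the boundary of a ball complementary to $C_t$, so it bounds a disk $E$ in that ball. Add the fin $E$. This replaces one frontier disk by two.
\item At a maximum, $\partial e$ bounds a frontier disk $e'$, and $e\cup e'$ bounds a ball $E$ complementary to $C_t$. Add the fin $E$. This removes a frontier disk.
\end{itemize}

The choices here do not matter. Indeed, for regular values $t<t'$ of $f|_S$,
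\begin{equation}\label{unique}
C_{t'}\text{ is determined by }C_t\text{ and }R_{t'},\text{ up to isotopy fixing }C_t\cup S,
\end{equation}
because its frontier is a system of disjoint disks, with given boundary, in a union of balls.

Now let $M_i=W_i\cup_S C$ and consider the submanifolds
\[
A^i_t=(W_i\cap\{f\leq t\})\cup C_t\ \subset\ M_i .
\]
Each critical point of $f$ in $W_i$ attaches a handle to $A^i_t$. At a tangency of index $k$, a slab or a fin is added on each side of $S$. Two slabs form a $k$-handle with core $e$. Two fins form a $(k+1)$-handle, whose core is the union of their cells. A slab and a fin form a trivial step, because $E$ collapses from its free face $e$. Thus the $A^i_t$ form a filtration of $M_i$, to which the tangencies contribute as follows:
\begin{equation}\label{table}
\begin{array}{l|c|c}
 & \text{enters }W_i & \text{leaves }W_i\\ \hline
\text{minimum} & \text{0-handle} & \text{trivial}\\
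\text{merge} & \text{1-handle} & \text{trivial}\\
\text{split} & \text{trivial} & \text{2-handle}\\
\text{maximum} & \text{trivial} & \text{3-handle}
\end{array}
\end{equation}

\begin{Def}
Let $\Sigma_i$ be the Heegaard splitting of $M_i$ determined by this filtration. We call $(\Sigma_1,\Sigma_2)$ the \textit{cut} of $f$ along $S$.
\end{Def}

\begin{Lem}\label{sumlem}
The cut satisfies $g(\Sigma_1)+g(\Sigma_2)=g(\Sigma)$. Moreover $g(\Sigma_i)\geq g(f^{-1}(t)\cap W_i)$ for every regular level transverse to $S$.
\end{Lem}

\begin{proof}
A minimum adds a component to $R_t$. Every circle separates $S$, so a merge joins two different components of $R_t$. Splits and maxima do not change the number of components. In the end $R_t=S$, so there is exactly one more minimum than there are merges.

Each tangency enters exactly one side. By~\eqref{table}, each minimum therefore gives a 0-handle to exactly one of the two filtrations, and each merge gives a 1-handle to exactly one. If $f$ has $n_k$ critical points of index $k$, then
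\[
g(\Sigma_1)+g(\Sigma_2)=2+(n_1-n_0)-1=g(\Sigma).
\]
The surface $\partial A^i_t$ is $f^{-1}(t)\cap W_i$ capped off with disks, so the second claim follows from Lemma~\ref{levellem}.
\end{proof}

\begin{Lem}\label{stdlem}
Suppose $\Sigma$ is the connected sum of $\Sigma_1$ and $\Sigma_2$ along $S$. Then there is a Morse function $f$, with splitting $\Sigma$ and with $\Sigma$ as a level surface, whose cut along $S$ is $(\Sigma_1,\Sigma_2)$.
\end{Lem}

\begin{proof}
The disk $S\cap H_1$ cuts $H_1$ into two handlebodies. So there is a Morse function on $H_1$, constant on $\Sigma$ and with critical points of indices 0 and 1 only, for which this disk is the ascending disk of a critical point of index 1. Do the same, upside down, in $H_2$. Perturb the resulting function so that $S$ is in general position. Then $f|_S$ has only a minimum, below $\Sigma$, and a maximum, above $\Sigma$. In the filtration of $M_i$, the handles below the level of $\Sigma$ have index at most 1 and those above have index at least 2. Its splitting is therefore $\Sigma\cap W_i$ capped off with a disk.
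\end{proof}

\section{How the cut changes when the sphere moves}\label{movesect}

An \textit{exchange} on a pair of Heegaard splittings stabilizes one of them once and destabilizes the other once. When a sphere moves by an isotopy, we extend this to an ambient isotopy and use it to identify the manifolds $M_i$ at different times.

\begin{Prop}\label{moveprop}
If $S$ and $S'$ are isotopic separating spheres, both in general position, then the cuts of $f$ along $S$ and $S'$ are related by isotopies and finitely many exchanges.
\end{Prop}

\begin{proof}
By Cerf theory~\cite{cerf}, we can choose the isotopy $S_s$ so that $S_s$ is in general position except at finitely many times, at each of which exactly one of the following occurs:
\begin{enumerate}
\item two tangencies are born or cancel;
\item a tangency passes the level of another tangency, or of a critical point of $f$;
\item the sphere passes through a critical point of $f$.
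\end{enumerate}
Between these times the two filtrations change by isotopy. We will show that at each event, each $\Sigma_i$ is unchanged, stabilized once or destabilized once. The sum of the two genera is constant by Lemma~\ref{sumlem}, so this proves the proposition.

Fix $i$ and an event at level $t_0$. Choose $t_-<t_0<t_+$ close to $t_0$. By~\eqref{unique}, we may assume that the filtrations of $M_i$ just before and just after the event agree for $t\leq t_-$ and for $t\geq t_+$. Only the steps from $A^i_{t_-}$ to $A^i_{t_+}$ need to be compared. If each version contains exactly one handle, of the same index, then the splittings agree by (F1).

\medskip\noindent\textit{Event 1.}
The two new tangencies enter the same side, and they are consecutive. There are two possibilities.

They may be a minimum and a saddle which joins the new circle to an old one. This saddle is a merge. By~\eqref{table}, the pair contributes either nothing, or a 0-handle and a 1-handle with exactly one foot on it.

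Otherwise they are a saddle which cuts off a small disk, and a maximum which fills this disk. This saddle is a split. The pair contributes either nothing, or a 2-handle and a 3-handle which meets exactly one side of it.

In both cases $\Sigma_i$ is unchanged, by (F3).

\medskip\noindent\textit{Event 2.}
The handle at a critical point of $f$ lies away from $S$ and $C$, so it commutes with the step at a tangency by (F2). Suppose then that two tangencies pass each other. Their cells $e_1$ and $e_2$ are disjoint, and both are attached to $R_{t_-}$. Call the event \textit{exceptional} if $e_1$ and $e_2$ are arcs joining the same two distinct circles of $\partial R_{t_-}$.

Suppose the event is not exceptional. Each cell determines a slab or fin on $C_{t_-}$, and we claim that these can be chosen disjoint. This is clear if one of them is a slab, which lies near its own cell. It is also clear if one of them is the fin at a maximum, which is a whole complementary ball. If both tangencies are splits and their arcs end on the same circle, then the arcs lie on the same side of that circle in the sphere $S$. Their endpoints are therefore unlinked. So for two splits, $e_1'$ and $e_2'$ can always be chosen disjoint, and the curves $e_1\cup e_1'$ and $e_2\cup e_2'$ bound disjoint disks in the complementary balls. This proves the claim.

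Also, the type of each tangency does not depend on the order. A split remains a split after the other step, because its arc $e'$ remains in the frontier. A merge remains a merge unless the other step joins its two circles, which is the exceptional case. Thus the two filtrations perform the same two disjoint steps in opposite orders, and $\Sigma_i$ is unchanged by (F2).

Now suppose the event is exceptional. Whichever tangency comes first is a merge, and the other is a split. If both enter $W_i$, each order gives a single 1-handle. If both leave $W_i$, each order gives a single 2-handle. In these cases $\Sigma_i$ is unchanged.

Finally, suppose that the tangency with cell $e_1$ enters $W_i$ and the one with cell $e_2$ leaves it. If $e_2$ comes first, then both steps are trivial. If $e_1$ comes first, we get a 1-handle with core $e_1$, followed by a 2-handle. The attaching circle of the 2-handle consists of an arc in $W_i$ and an arc in $C$. The arc in $W_i$ lies near $e_2$, so it misses the 1-handle. The arc in $C$ lies in the disk formed from two frontier disks and the band along $e_1$. It runs from one of these disks to the other, so it can be chosen to run over the band exactly once. Hence the two handles cancel. By (F3), the two splittings differ by one stabilization.

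\medskip\noindent\textit{Event 3.}
Let $p$ be the critical point. Generically the sphere crosses $p$ with non-zero speed, and the Hessian of $f$ is non-degenerate on its tangent plane. By the Morse lemma with a parameter, after reparametrizing $s$ there are coordinates near $p$ in which
\[
f=f(p)\pm z^2+Q(x,y),\qquad S_s=\{z=s\}.
\]
Let $k$ be the index of $Q$. For $s\neq0$ there is one tangency near $p$, at $(0,0,s)$. It has index $k$, and its type does not depend on the sign of $s$. We compare the filtration of $M_i$ when $p\in W_i$ with the filtration when $p\notin W_i$.

Suppose the sign of $z^2$ is positive. If $p\notin W_i$, the sublevel set in $W_i$ gains a slab. If $p\in W_i$, it gains a $k$-handle at $p$ and then a fin. The cell $e'$ of this fin meets the belt sphere of the $k$-handle in one point, on the $z$-axis. If $C_t$ gains a slab, each filtration has a single $k$-handle. If $C_t$ gains a fin, the first has no handle and the second has a cancelling pair of indices $k$ and $k+1$.

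Suppose the sign is negative. If $p\notin W_i$, the sublevel set in $W_i$ gains a fin. If $p\in W_i$, it gains a slab and then a $(k+1)$-handle at $p$. The attaching sphere of this handle runs over the slab once, at a point of the $z$-axis. If $C_t$ gains a fin, each filtration has a single $(k+1)$-handle. If $C_t$ gains a slab, the first has no handle and the second has a cancelling pair of indices $k$ and $k+1$.

In every case, (F1) and (F3) show that the two splittings differ by at most one stabilization.
\end{proof}

\section{Proof of the Main Theorem}\label{mainsect}

We first treat a sphere which bounds a ball $B$. Let $W_2=B$, and use $B$ itself as the cap for $W_1$. Then $M_1=M$ and $M_2=S^3$.

\begin{Lem}\label{balllem}
Let $f$ be a Morse function with distinct critical values and splitting $\Sigma$. Let $B$ be a ball with boundary in general position, and let $(\Sigma_1,\Sigma_2)$ be the cut along $\partial B$. Then $\Sigma$ is isotopic to the $g(\Sigma_2)$-fold stabilization of $\Sigma_1$. In particular, if a regular level of $f$ transverse to $\partial B$ meets $B$ in a surface of genus at least $k$, then $\Sigma$ is a $k$-fold stabilization.
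\end{Lem}

\begin{proof}
Isotope $B$ to a small round ball $B'$ in a chart where $f$ is linear, such that $f(B')$ contains no critical value. For this ball we can take $C_t=B'\cap\{f\leq t\}$. The first splitting of the cut along $\partial B'$ is then $\Sigma$ itself.

By Proposition~\ref{moveprop}, there is a sequence of exchanges from this cut to $(\Sigma_1,\Sigma_2)$. The second splitting of each pair has non-negative genus, so by Lemma~\ref{sumlem} the first never has genus greater than $g(\Sigma)$. Its stabilization of genus $g(\Sigma)$ is therefore defined throughout the sequence, and it never changes. At the start it is $\Sigma$. At the end it is the $g(\Sigma_2)$-fold stabilization of $\Sigma_1$. The last claim follows from the inequality in Lemma~\ref{sumlem}.
\end{proof}

\begin{proof}[Proof of part (1) of the Main Theorem]
The $k$ unknotted handles of a $k$-fold stabilization can be placed in one ball. Conversely, suppose $g(\Sigma\cap B)\geq k$. Choose a Morse function with splitting $\Sigma$ which has $\Sigma$ as a level surface. Perturb $\partial B$ into general position and apply Lemma~\ref{balllem}.
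\end{proof}

\begin{Coro}[Waldhausen's theorem]
Every Heegaard splitting of $S^3$ of genus $g$ is the $g$-fold stabilization of the genus zero splitting.
\end{Coro}

\begin{proof}
The whole surface lies in a ball.
\end{proof}

The next corollary strengthens Frohman's lemma.

\begin{Coro}\label{linkcoro}
If knots $\alpha\subset\operatorname{int}H_1$ and $\beta\subset\operatorname{int}H_2$ form a non-split link inside some ball, then $\Sigma$ is stabilized. In particular, $\Sigma$ is stabilized if one of its cores is isotopic into a ball.
\end{Coro}

\begin{proof}
Let $B$ be the ball, with boundary transverse to $\Sigma$. If $\Sigma$ is not stabilized, then $\Sigma\cap B$ is planar. Capping it off in $B\cup C=S^3$ gives disjoint spheres whose union separates $\alpha$ from $\beta$. One of these spheres splits the link.

If a core is isotopic into a ball, then it lies in the interior of some ball. Shrink $H_1$ or $H_2$ to a thin neighborhood of its spine, and apply the first claim to the core and a small meridian.
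\end{proof}

\begin{Coro}[The strong Haken theorem]\label{hakencoro}
Every sphere $S\subset M$ is isotopic to one which meets $\Sigma$ transversely in a single circle.
\end{Coro}

\begin{proof}
Let $f$ be a Morse function with splitting $\Sigma$. Isotope $S$ so that a neighborhood in $S$ of a small disk $\delta\subset S$ lies in a regular level $f^{-1}(t)$. Thicken the disk $\Delta=S\setminus\operatorname{int}\delta$ to a ball $B$ in which $\Delta$ is properly embedded, with $B\cap\delta=\partial\delta$. We may assume that $\partial B$ is in general position and transverse to $f^{-1}(t)$. Cut $f$ along $\partial B$.

In the surface $\partial A^1_t\subset M$, the disk $\delta$ is capped off by a disk in $B$. That disk has the same boundary as $\Delta$, so it is isotopic to $\Delta$ in $B$. Hence we may assume that $S$ is a component of $\partial A^1_t$.

To form $\Sigma_1$, amalgamate the steps below level $t$, then those above, and finally the two results. This exhibits $\Sigma_1$ as $\partial A^1_t$ with tubes attached on both sides. So $S$ consists of a planar subsurface of $\Sigma_1$, some disks in the first handlebody and some disks in the second. Choose a circle in the planar subsurface which separates the two kinds of disks. Push the two halves of $S$ slightly into the corresponding handlebodies. Now $S$ meets $\Sigma_1$ in one circle. By Lemma~\ref{balllem}, $\Sigma$ is isotopic to a stabilization of $\Sigma_1$, and the new handles can be added away from $S$.
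\end{proof}

\begin{proof}[Proof of part (2) of the Main Theorem]
By Corollary~\ref{hakencoro}, $\Sigma$ is the connected sum of splittings $\Sigma_1'$ and $\Sigma_2'$ along a sphere $S'$ isotopic to $S$. Choose $f$ for $S'$ as in Lemma~\ref{stdlem}. Perturb $S$ into general position, which does not change $g(\Sigma\cap W_i)$. Let $(\Sigma_1,\Sigma_2)$ be the cut of $f$ along $S$. Since $\Sigma$ is a level surface of $f$, Lemma~\ref{sumlem} gives $g(\Sigma_i)\geq g(\Sigma\cap W_i)$.

By Proposition~\ref{moveprop}, the pairs $(\Sigma_1,\Sigma_2)$ and $(\Sigma_1',\Sigma_2')$ are related by exchanges. An exchange does not alter the connected sum, since the sums before and after it are stabilizations of the same splitting. Hence $\Sigma$ is isotopic to the connected sum of $\Sigma_1$ and $\Sigma_2$ along $S$.
\end{proof}

\begin{Coro}[The Gordon conjecture]
A connected sum of unstabilized Heegaard splittings is unstabilized.
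\end{Coro}

\begin{proof}
Let $\Sigma$ be the sum of unstabilized splittings $\Sigma_1$ and $\Sigma_2$ along $S$, and choose $f$ as in Lemma~\ref{stdlem}. No exchange can be performed on $(\Sigma_1,\Sigma_2)$. So this pair is the cut along every sphere in general position which is isotopic to $S$.

If $\Sigma$ is stabilized, some ball $B$ meets it in a punctured torus. Isotope $S$ off $B$, say so that $B\subset W_1$. Then a level surface of the filtration of $M_1$ meets $B$ in a punctured torus. By Lemma~\ref{balllem}, applied in $M_1$, the splitting $\Sigma_1$ is stabilized. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{spinethm}}\label{spinesect}

Assume from now on that $g(\Sigma)\geq2$. We begin by constructing local knots from a weak reduction.

\begin{Lem}\label{knotlem}
Suppose $\Sigma$ is weakly reducible, and let $J$ be a two-bridge knot. There are a spine $K$, a core $\kappa\subset K$ and a ball $B$ such that $\kappa\cap B$ is a single arc of type $J$. If $\Sigma$ is unstabilized, then $B$ has no trivial cones.
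\end{Lem}

\begin{proof}
Let $D_1\subset H_1$ and $D_2\subset H_2$ be disjoint essential disks. If $D_1$ separates $H_1$, it cuts off a handlebody of positive genus which misses $D_2$. Replace $D_1$ by a non-separating disk in that handlebody, and then do the same for $D_2$. Now $a=\partial D_1$ and $b=\partial D_2$ are both non-separating. Either $\Sigma\setminus(a\cup b)$ is connected, or it has two components, each adjacent to one side of $a$ and one side of $b$. In both cases there is a simple closed curve $\lambda\subset\Sigma$ which crosses each of $a$ and $b$ exactly once.

Write $H_1=H'\cup h$, where $h$ is a 1-handle with cocore $D_1$ and feet $D^+,D^-\subset\partial H'$. Let $Z$ be a regular neighborhood in $\partial H'$ of
\[
b\cup(\lambda\setminus h)\cup D^+\cup D^- .
\]
This is an annulus with core $b$, and $D^+$ and $D^-$ lie on opposite sides of $b$. Let $Z\times[0,1]\subset H'$ be a collar, with $Z=Z\times\{1\}$. Let $B$ be the union of this solid torus and a neighborhood of $D_2$ in $H_2$. Since $b$ is a longitude of the solid torus, $B$ is a ball.

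Let $x^\pm$ be the center of $D^\pm$. Let $\alpha\subset Z$ be any embedded arc from $x^+$ to $x^-$ which meets each $D^\pm$ in a radius. Put
\[
\tau=\bigl(\{x^+,x^-\}\times[\tfrac12,1]\bigr)\cup\bigl(\alpha\times\{\tfrac12\}\bigr),\qquad \kappa=\tau\cup c,
\]
where $c$ is the core arc of $h$. Then $\kappa\cap B=\tau$.

Let $K_1'$ be a spine of $H'$ disjoint from the collar. Form $K_1$ by joining $\kappa$ to $K_1'$ with a vertical arc from the midpoint of $\alpha\times\{\frac12\}$. This is a spine of $H_1$. Indeed, it comes from the spine consisting of $K_1'$, $c$ and two vertical arcs by sliding the lower ends of those arcs together along $\alpha$, and then sliding one of them up the other. Let $K_2$ be a spine of $H_2$ which meets $D_2$ in one point, and let $K=K_1\cup K_2$.

Consider the four-holed sphere $\Pi=Z\setminus\operatorname{int}(D^+\cup D^-)$. Let $a_0\subset\Pi$ be the boundary of a neighborhood of $D^+\cup\alpha\cup D^-$. The exterior of $\tau$ in $B$ is $\Pi\times I$ with one 2-handle attached to the bottom along $a_0$ and one attached to the top along $b$. This is the exterior of the two-bridge knot determined by the curves $a_0$ and $b$, and $\partial D^+$ is a meridian both of that knot and of $\tau$. As $\alpha$ varies, $a_0$ runs through all curves which separate $\partial D^+\cup\partial D^-$ from $\partial Z$. Any two-bridge knot is given by two curves in a four-holed sphere which pair the holes in different ways, and a homeomorphism to $\Pi$ carries these to $b$ and such a curve $a_0$. So we can choose $\alpha$ so that $\tau$ has type $J$.

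Finally, suppose $G\times I$ is a trivial cone. The graph $K\setminus\operatorname{int}B$ has three components: the arc $c$, the graph $K_1'$ with an arc attached, and $K_2$ with an arc removed. The last two contain cycles, because $g(\Sigma)\geq2$. The ends of $G$ lie on $\partial B$ and are approached from outside. Hence either $G$ contains a cycle or $G=c$. In the first case the cone isotopes a core into $\partial B$. In the second it isotopes $\kappa$ into $B$. Either way, $\Sigma$ is stabilized by Corollary~\ref{linkcoro}.
\end{proof}

For stabilizations of strongly irreducible splittings, the next lemma was observed in~\cite{johnson}, with a different example.

\begin{Lem}\label{stablem}
If $\Sigma$ is stabilized, then some spine of $\Sigma$ is not locally unknotted.
\end{Lem}

\begin{proof}
Let $\Sigma$ be the stabilization of a splitting $\Sigma'$ with spine $K_1'\cup K_2'$. Choose a ball $B$ which contains the new handle and misses $K_1'\cup K_2'$. Then $\Sigma$ has a spine $K$ in which $K_i$ consists of $K_i'$, one component of a Hopf link in $B$, and an arc joining them which crosses $\partial B$ once. The graph $K\cap B$ contains a Hopf link, so it is not unknotted.

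The graph $G$ of a trivial cone would contain $K_1'$ or $K_2'$, say $K_1'$. The cone would then give a homotopy of $K_1'$ into $B$ within $M\setminus K_2'$. This is impossible, because $K_1'$ is a deformation retract of $M\setminus K_2'$ and $g(\Sigma')\geq1$.
\end{proof}

For the last lemma we use \cite[Proposition 3.1]{johnson}, in the following form. Let $\Sigma$ be strongly irreducible, of genus at least two, with spine $K$. Let $B$ be a ball with boundary transverse to $K$. Then some level surface of the product $M\setminus K\cong\Sigma\times(-1,1)$ has no essential curve lying in $B$.

\begin{Lem}\label{silem}
If $\Sigma$ is strongly irreducible, then no core has a non-trivial local knot.
\end{Lem}

\begin{proof}
Let $B$ meet a core $\kappa$ in a single arc, and let $K$ be a spine containing $\kappa$. After a small isotopy of $B$, the result just quoted gives a level surface $F$, transverse to $\partial B$, with no essential curve in $B$. The curves of $F\cap\partial B$ bound disks in $F$, and the complement of these disks lies outside $B$. There is an embedded annulus from $\kappa$ to a curve in $F$. We can choose this curve to miss the disks, and so to miss $B$.

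The annulus meets $\partial B$ in circles and a single arc $\delta$, which joins the two points of $\kappa\cap\partial B$. This arc cuts off a disk $\Delta$ from the annulus, bounded by $\delta$ and an arc of $\kappa$. Each circle of $\Delta\cap\partial B$ bounds a disk in $\partial B$ which misses $\delta$, and hence misses $\kappa$. Surgery on innermost such disks gives a new disk $\Delta$, with the same boundary and with interior disjoint from $\partial B\cup\kappa$.

If $\Delta$ lies outside $B$, then $\kappa$ is isotopic into $B$. By Corollary~\ref{linkcoro}, $\Sigma$ is then stabilized, and so it is weakly reducible since $g(\Sigma)\geq2$. Thus $\Delta$ lies inside $B$, and the arc $\kappa\cap B$ is unknotted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{spinethm}]
Suppose $\Sigma$ is strongly irreducible. Then (b) holds by the main theorem of~\cite{johnson}, and (c) holds by Lemma~\ref{silem}.

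Suppose $\Sigma$ is weakly reducible. By Lemma~\ref{knotlem}, every two-bridge knot is a local knot of some core, so (c) fails. If $\Sigma$ is stabilized, then (b) fails by Lemma~\ref{stablem}. Otherwise, apply Lemma~\ref{knotlem} with $J$ a trefoil. The ball $B$ has no trivial cones, and $K\cap B$ contains a knotted arc. So (b) fails in this case as well.
\end{proof}

\end{document}
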